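\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\phiKM}[1]{\varphi_{\mathrm{KM}}^{(#1)}}

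\begin{document}
\title[Hodge Type Theorems for Manifolds of Quaternionic Type]{Hodge Type Theorems for Arithmetic Manifolds of Quaternionic Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the low degree cohomology of the compact congruence quotients of $\SO(n,1)$ and $\SO(n,2)$ that arise from skew-Hermitian forms over quaternion division algebras.
We show that it is generated by Kudla--Millson theta forms, by comparing the trivial zeros of twisted standard $L$-functions with Arthur's transfer to the general linear group.
It follows that the cohomology of these hyperbolic $n$-manifolds is spanned by totally geodesic cycles in every even degree below $n/3$, and is virtually generated by classes of degree one in every degree below $n/3$.
For the corresponding Shimura varieties of dimension $n\geq 8$, we obtain the Hodge conjecture for cycles of dimension or codimension at most $n/3$.
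\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theta series of Kudla and Millson take values in closed differential forms on arithmetic quotients of $\SO(n,q)$, and their Fourier coefficients are dual to totally geodesic cycles~\cite{KM86} \cite{KM90}.
Bergeron, Millson and Moeglin proved that these forms account for much of the cohomology in low degree~\cite{BMM17}.
For a closed congruence hyperbolic $n$-manifold defined by a quadratic form, they showed that totally geodesic cycles span the cohomology in degrees below $n/3$.
Their method also gives cases of the Hodge conjecture for orthogonal and unitary Shimura varieties~\cite{BMM17} \cite{BMM16}, and the Noether--Lefschetz conjecture~\cite{BLMM17}.

On the orthogonal side, these theorems concern groups of \emph{quadratic forms}.
When $n+q$ is even there is a second family of arithmetic lattices in $\SO(n,q)$, given by \emph{skew-Hermitian forms over quaternion division algebras}.
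The two families contain all arithmetic hyperbolic manifolds of dimension $n\geq4$, $n\neq7$.
Those of the second family have no closed totally geodesic hypersurfaces.
Non-zero cohomology classes on them were constructed in~\cite{Li92} \cite{LM93} \cite{RV93}, and their spectrum was studied in~\cite{BC13}.
Theta classes on related Shimura varieties appear in the work of Ichino and Prasanna~\cite{IP23}.
To our knowledge, it was not known which classes generate the cohomology in this setting.
We answer this question in the range of degrees of~\cite{BMM17}.

\subsection{The manifolds}
Let $F$ be a totally real number field, and let $D$ be a quaternion division algebra over $F$ that splits at every real place.
Let $V$ be an anisotropic skew-Hermitian space of rank $m$ over $D$, with unitary group $H$.
At a real place, $H$ is an orthogonal group in $2m$ variables.
We assume that it is $\Or(n,q)$ at one place $v_1$ and compact at the other ones, where
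\[
q=1,\ n\geq5,\qquad\text{or}\qquad q=2,\ n\geq 8.
\]
Let $H_\infty^0$ be the identity component of $H(F\otimes\R)$, and let $\dom$ be its symmetric space.
In this paper a \emph{congruence subgroup} is a torsion-free congruence subgroup $\Gamma$ of $H(F)\cap H_\infty^0$.
The quotient
\[
X_\Gamma=\Gamma\backslash\dom
\]
is a closed hyperbolic $n$-manifold if $q=1$, and a smooth projective variety of dimension $n$ if $q=2$.

\subsection{Totally geodesic cycles and cup products}
Our first result describes the cohomology of the hyperbolic manifolds.
Submanifolds are understood to be closed, oriented and immersed.

\begin{theorem}\label{thm:hyp}
Let $q=1$ and $1\leq j<n/3$.
\begin{enumerate}[label=(\roman*)]
\item Every class in $H^j(X_\Gamma,\Q)$ becomes, on some congruence cover, a linear combination of cup products of classes of degree one.
\item If $j$ is even, then $H^j(X_\Gamma,\Q)$ is spanned by the classes of totally geodesic submanifolds of codimension $j$.
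\item If $j$ is odd, then $H^j(X_\Gamma,\Q)$ is spanned by the Gysin images of the groups $H^1(Y,\Q)$, where $Y$ is totally geodesic of codimension $j-1$.
\end{enumerate}
\end{theorem}

The case $j=2$ has the following consequence.

\begin{corollary}\label{cor:ext}
If $q=1$ and $n\geq7$, then every central extension of $\Gamma$ by $\Z$ is linear, and hence residually finite.
\end{corollary}

\subsection{The Hodge conjecture}
For $q=2$, the subspaces of $V$ give special cycles of even codimension only.
The theta forms still produce algebraic cycles in odd codimension.

\begin{theorem}\label{thm:hodge}
Let $q=2$ and $1\leq j\leq n/3$.
Every class in $H^{j,j}(X_\Gamma)$ becomes, on some congruence cover, a linear combination of products of divisor classes.
The Hodge conjecture holds for $X_\Gamma$ in codimensions $j$ and $n-j$.
\end{theorem}

We make no claim outside the stated ranges of $j$.
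As in~\cite{BMM17}, the proofs depend on Arthur's work~\cite{Art13}.
We use it only through the weak transfer to $\GL_{2m}$ in Theorem~\ref{thm:transfer}.
The published proof of that theorem assumes the twisted weighted fundamental lemma, and our three results inherit this assumption.

\subsection{Comparison with the case of quadratic forms}
We follow the plan of~\cite{BMM17}.
A cohomological automorphic representation $\pi$ of low degree should have a long block in its Arthur parameter.
Such a block gives a pole of the standard $L$-function, and the pole shows that $\pi$ is a theta lift.
The last implication goes back to Kudla--Rallis~\cite{KR94} and Moeglin~\cite{Moe97}, and is due to Yamana~\cite{Yam14} for quaternionic groups.

The first step is carried out differently here.
In~\cite{BMM17} the long block is found with the local endoscopic theory at $v_1$.
We observe that the Gamma factor of $\pi$ at $v_1$ has a pole to the right of the center.
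This forces all twists of the finite $L$-function in a large family to vanish at that point, which is impossible without a long block.
Playing such forced zeros against the non-vanishing of twists is an idea of Luo, Rudnick and Sarnak~\cite{LRS95}.
It allows us to work without local Arthur packets or a multiplicity formula for $H$.

\section{Preliminaries}\label{sec:prelim}
We write $\A$ and $\A_f$ for the adeles and finite adeles of $F$, and put $F_\infty=F\otimes\R$.
Throughout the paper we fix $j\geq1$ with $3j<n+q-1=2m-1$, and define
\[
e\coloneqq 2m-2j-1,\qquad s_1\coloneqq\frac{e-1}{2}.
\]
The integer $e$ is odd and larger than $j$.
Therefore
\begin{equation}\label{eq:range}
e\geq3,\qquad 2j<n,\qquad 2m=e+2j+1\leq 3e-1.
\end{equation}

\subsection{The group $H$}\label{sec:group}
The identity component $H^\circ$ of the algebraic group $H$ is an inner form of a quasi-split $\SO_{2m}$.
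Since $D$ is a division algebra, $H(F)=H^\circ(F)$.
Similarly, $H(F_v)=H^\circ(F_v)$ if $D$ ramifies at $v$.
If $D$ splits at $v$, Morita equivalence identifies $H(F_v)$ with the orthogonal group of a quadratic space $V_v^\natural$ of dimension $2m$.
We choose these identifications to be integral at almost all places.
At the real places we normalize them so that $V_v^\natural$ has signature $(n,q)$ or $(2m,0)$.

Let $\eta$ be a Hecke character of $F$ with $\eta^2=1$.
Its composition with the local spinor norms is a character $\nu_\eta$ of $H(\A)$.
This character is trivial on $H(F)=H^\circ(F)$.

The quotient $H(F)\backslash H(\A)$ is compact.
Hence the space $\Ac$ of automorphic forms on it is a direct sum of irreducible representations, all of which are cuspidal.

\subsection{Cohomological representations}\label{sec:coh}
Let $K$ be a maximal compact subgroup of $H(F_\infty)$, with identity component $K^0$.
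Let $\hf=\mathfrak{k}\oplus\pf$ be the complexified Cartan decomposition.
We denote by $\pi_j$ the Vogan--Zuckerman module of $\SO_0(n,q)$ with trivial coefficients and Levi subgroup $\mathrm{U}(1)^j\times\SO_0(n-2j,q)$.
We regard it as an $(\hf,K^0)$-module on which the compact factors act trivially.
We need the following facts; see~\cite[Theorems~2.5, 3.3, 5.6 and~6.16]{VZ84} and~\cite[Section~5]{BMM17}.

\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The infinitesimal character of $\pi_j$ is that of the trivial representation.
\item\label{C2} Every $\SO(n)$-type of $\pi_j$ has highest weight $(a_1,\dots,a_j,0,\dots,0)$ with all $a_i\geq q$.
The lowest $K^0$-type $\mu_j$ has $a_1=\dots=a_j=q$ and is trivial on $\SO(q)$.
It occurs once in $\pi_j$ and once in $\wedge^{qj}\pf$, and it is the only $K^0$-type that they share.
\item\label{C3} The Langlands data of $\pi_j$ contain a character of $\GL_1(\R)$ with exponent $s_1$.
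This exponent is the first coordinate of the half sum of the positive restricted roots of $\SO(n-2j,q)$.
\item\label{C4} If $q=1$, then $\pi_j$ is the only irreducible unitary module with cohomology in degree $j$.
If $q=2$, it is the only one with primitive cohomology of type $(j,j)$, and no unitary module has cohomology of type $(2,0)$.
\end{enumerate}

We put $P^j(X_\Gamma)=H^j(X_\Gamma,\C)$ if $q=1$.
If $q=2$, we let $P^j(X_\Gamma)$ be the primitive part of $H^{j,j}(X_\Gamma)$ for the invariant K\"ahler form.
Let $\Ac_j\subset\Ac$ be the $\pi_j$-isotypic subspace, and let
\[
\Hc\coloneqq\Hom_{K^0}(\wedge^{qj}\pf,\Ac_j)=\Hom_{K^0}(\mu_j,\Ac_j).
\]
The group $K\times H(\A_f)$ acts on $\Hc$, and $\Ac_j\cong\pi_j\otimes\Hc$ as an $(\hf,K^0)$-module.

Suppose that $\Gamma=H(F)\cap H_\infty^0K_f$ for a compact open subgroup $K_f\subset H(\A_f)$.
A harmonic form on $X_\Gamma$ gives a vector-valued function on the open and closed set $H(F)H_\infty^0K_f$, which we extend by zero.
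By Matsushima's formula and~\ref{C4}, this embeds $P^j(X_\Gamma)$ in $\Hc$.

\subsection{The Kudla--Millson theta forms}\label{sec:theta}
Let $W_r$ be the Hermitian space $D^r$ with the form $\sum\bar x_iy_i$, and let $G_r$ be its unitary group.
Since $D$ splits at the real places, every non-degenerate Hermitian space of rank $r$ over $D$ is isometric to $W_r$.
In particular $W_r$ is split when $r$ is even.
The algebraic group $G_r$ is connected, and $G_r(F_v)\cong\Sp_{2r}(\R)$ at each real place.

Fix a non-trivial additive character of $\A/F$.
Let $\omega$ be the Weil representation of $G_r(\A)\times H(\A)$, with the splittings of~\cite{Kud94}.
We write its space as $\Sc_{r,\infty}\otimes\Sc_{r,f}$, and denote by $\theta$ the theta functional on it.
At a real place $v$ it is the usual Weil representation of $\Sp_{2r}(\R)\times\Or(V_v^\natural)$.

Let $\phiKM{j}$ be the Kudla--Millson Schwartz form of genus $j$ at $v_1$, multiplied by the Gaussians at the other real places~\cite{KM86}.
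It is a closed $H^0_\infty$-invariant $qj$-form on $\dom$ with values in $\Sc_{j,\infty}$, of type $(j,j)$ if $q=2$.
We also view it as an element of $\Hom_{K^0}(\wedge^{qj}\pf,\Sc_{j,\infty})$, and as such it is an eigenvector for $K$.

\begin{definition}
The \emph{theta form} of $\varphi\in\Sc_{j,f}$ is
\[
\Theta_j(g,h,\varphi)\coloneqq\theta\big(\omega(g,h)(\phiKM{j}\otimes\varphi)\big),\qquad g\in G_j(\A),\ h\in H(\A).
\]
We denote by $\Theta_j(\varphi)$ the differential form on $\dom$ obtained by taking $g=1$ and $h\in H_\infty^0$.
\end{definition}

The form $\Theta_j(\varphi)$ is closed and invariant under a congruence subgroup.
The decomposition $W_j=W_1^{\oplus j}$ identifies the Weil representation for $W_j$ with the $j$-th tensor power of the one for $W_1$.
We choose the maximal compact subgroups compatibly, so that $\phiKM{j}$ is the exterior product of $j$ copies of $\phiKM{1}$.
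Then
\begin{equation}\label{eq:product}
\Theta_j(\varphi_1\otimes\dots\otimes\varphi_j)=\Theta_1(\varphi_1)\wedge\dots\wedge\Theta_1(\varphi_j).
\end{equation}

The \emph{theta lift} of $\pi\subset\Ac$ to $G_r$ is the span of the functions
\begin{equation}\label{eq:lift}
B(\Phi,f)(g)\coloneqq\int_{H(F)\backslash H(\A)}\theta(\omega(g,h)\Phi)\overline{f(h)}\,dh,\qquad \Phi\in\Sc_{r,\infty}\otimes\Sc_{r,f},\ f\in\pi.
\end{equation}

\subsection{Standard $L$-functions}
Let $\pi\subset\Ac$ be irreducible, and let $\chi$ be a Hecke character of finite order.
We denote by $L(s,\pi\times\chi)$ the completed standard $L$-function defined by the doubling method.
Its local factors have no zeros, and they are multiplicative in the Langlands data.
At an unramified place they are given by the Satake parameter in $\Or_{2m}(\C)$.

Let $S$ be a large finite set of places, which contains the real places and at least one finite place.
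The symbol $L^S$ means that we omit the factors in $S$ and those where $\chi$ ramifies.
The Satake parameters show that
\begin{equation}\label{eq:spinor}
L^S(s,\pi\otimes\nu_\eta)=L^S(s,\pi\times\eta).
\end{equation}

\begin{theorem}[{Yamana \cite[Theorems~9.1 and~10.1]{Yam14}}]\label{thm:yamana}
Let $\pi\subset\Ac$ be irreducible.
\begin{enumerate}[label=(\roman*)]
\item If $\chi^2\neq1$, then $L(s,\pi\times\chi)$ is entire.
\item Suppose that $L(s,\pi)$ has a pole at $s=m-r$, where $0\leq r\leq m-2$.
Then some twist of $\pi$ by an automorphic sign character of $H(\A)$ has a non-zero theta lift to $G_r$.
\end{enumerate}
\end{theorem}

The next result is applied to a constituent of the restriction of $\pi$ to $H^\circ(\A)$.
We use the version for inner forms in~\cite{Shi24}; see also~\cite[Section~4]{BC13}.

\begin{theorem}[Weak transfer]\label{thm:transfer}
There are unitary cuspidal representations $\tau_i$ of $\GL_{n_i}(\A)$ and integers $d_i\geq1$, with $\sum_in_id_i=2m$, such that
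\[
\mathop{\boxplus}_i\ \mathop{\boxplus}_{k=0}^{d_i-1}\ \tau_i\,|\det|^{k-(d_i-1)/2}
\]
has the same Satake parameters as $\pi$ outside $S$, and the same infinitesimal characters at the real places, under $\Or_{2m}(\C)\subset\GL_{2m}(\C)$.
\end{theorem}

We call the pairs $(\tau_i,d_i)$ the \emph{blocks} of $\pi$.
They give the factorization
\begin{equation}\label{eq:factor}
L^S(s,\pi\times\chi)=\prod_i\prod_{k=0}^{d_i-1}L^S\Big(s-\frac{d_i-1}{2}+k,\tau_i\otimes\chi\Big).
\end{equation}

We recall three facts about a unitary cuspidal representation $\tau$ of $\GL_N(\A)$.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The Langlands exponents of each $\tau_v$ have real part in $(-\frac12,\frac12)$; see~\cite{JS81}.
\item\label{L2} Neither $L(s,\tau)$ nor $L^S(s,\tau)$ vanishes for $\mathrm{Re}(s)\geq1$; see~\cite{JS76} and~\cite{JS81}.
By the functional equation, $L(s,\tau)$ does not vanish for $\mathrm{Re}(s)\leq0$.
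\item\label{L3} If $N=2$ and $\tau$ is not self-dual, then there is a quadratic character $\chi_1$, trivial at all places in $S$, with $L(\frac12,\tau\otimes\chi_1)\neq0$; see~\cite[Theorem~A]{FH95}.
\end{enumerate}

\section{The theta lifts of harmonic forms}\label{sec:main}
In this section we show that every irreducible $\pi\subset\Ac_j$ has a twist whose $L$-function has a pole at an integer $s\geq m-j$.
We then deduce that no non-zero class in $P^j(X_\Gamma)$ is orthogonal to all theta forms.

\subsection{Trivial zeros}
Fix an irreducible $\pi\subset\Ac_j$.
By~\ref{C3}, the Langlands data of $\pi_{v_1}$ contain a character $\epsilon|\cdot|^{s_1}$, where $\epsilon$ is trivial or the sign character.

\begin{lemma}\label{lem:zero}
Let $\chi$ be a Hecke character of finite order with $\chi^2\neq1$ and $\chi_{v_1}=\epsilon$.
Then $L^S(s,\pi\times\chi)$ vanishes at $s=s_1$.
\end{lemma}
\begin{proof}
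The local factor at $v_1$ is a product of Gamma factors.
One of them is $L(s-s_1,\epsilon\chi_{v_1})=\Gamma_\R(s-s_1)$, which has a pole at $s_1$.
No local factor has a zero, and the completed $L$-function is entire by Theorem~\ref{thm:yamana}.
\end{proof}

To find the factor of~\eqref{eq:factor} that causes this zero, we determine the Gamma factors of the blocks.

\begin{lemma}\label{lem:blocks}
Let $(\tau_i,d_i)$ be a block of $\pi$ with $d_i\geq2$.
\begin{enumerate}[label=(\roman*)]
\item The representation $\tau_i$ is self-dual.
\item If $n_i$ is odd, then $d_i$ is odd.
At most one block has $d_i\geq2$ and $n_i$ odd.
\item If $n_i$ is even and $\chi$ has finite order, then the archimedean factors of $L(z,\tau_i\otimes\chi)$ have no pole at any real $z>-(d_i-1)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a real place $v$.
To each entry $w$ of the infinitesimal character of $\tau_{i,v}$ attach the segment
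\[
I(w)=\Big\{w-\frac{d_i-1}{2},\ w-\frac{d_i-3}{2},\ \dots,\ w+\frac{d_i-1}{2}\Big\}.
\]
By~\ref{C1}, the segments of all blocks together form the multiset
\begin{equation}\label{eq:rho}
\{\pm(m-1),\dots,\pm1,0,0\}.
\end{equation}
In particular $w\in\frac{d_i-1}{2}+\Z$, and two segments can only meet in $0$.

The Langlands parameter of $\tau_{i,v}$ is a sum of irreducible representations of dimension one or two.
A summand of dimension one with entry $w$ has exponent $w\in\frac12\Z$, so $w=0$ by~\ref{L1}.
A summand of dimension two with entries $w>w'$ has exponent $(w+w')/2\in\frac12\Z$, so $w'=-w$.

Hence $\tau_i$ and its dual have the same entries.
The transfer of $\pi$ is self-dual by strong multiplicity one, so $(\tau_i^\vee,d_i)$ is also a block.
A segment of length at least two cannot occur twice in~\eqref{eq:rho}, and~(i) follows.

A summand of dimension one forces $d_i$ to be odd, and its segment then contains $1$.
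Thus at most one such summand occurs among all blocks with $d_i\geq2$.
This proves~(ii).
It also shows that all summands have dimension two when $n_i$ is even.
The segments $I(w)$ and $I(-w)$ of such a summand meet at most in $0$, so $w\geq(d_i-1)/2$.
Its Gamma factor is $\Gamma_\C(z+w)$ for every $\chi$ of finite order, which proves~(iii).
\end{proof}

\begin{proposition}\label{prop:block}
The representation $\pi$ has a block $(\eta,d)$, where $\eta$ is a Hecke character with $\eta^2=1$ and $d\geq e$ is odd.
\end{proposition}
\begin{proof}
It is enough to find a block with $n_i$ odd and $d_i\geq e$.
Indeed $n_id_i\leq 2m<3e$ then gives $n_i=1$, and Lemma~\ref{lem:blocks} gives the remaining assertions.
We assume that there is no such block and construct a character that contradicts Lemma~\ref{lem:zero}.

Let $J$ be the set of indices $i$ for which $d_i$ is even and $d_i\geq e-1$.
For $i\in J$ the integer $n_i$ is even.
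We claim that $\sum_{i\in J}n_i\leq2$.
Otherwise~\eqref{eq:range} gives
\[
4(e-1)\leq\sum_{i\in J}n_id_i\leq2m\leq3e-1.
\]
This forces $e=3$ and $m=4$, and all blocks belong to $J$.
As the $\tau_i$ are self-dual and the $d_i$ are even, all Satake parameters of $\pi$ outside $S$ then have determinant $1$.
On the other hand, $m=4$ means that $(n,q)=(7,1)$, so the discriminant of $V$ is not a square.
Thus $H^\circ$ is quasi-split but not split at infinitely many places, and there the determinant is $-1$.
This proves the claim.

Choose a Hecke character $\chi_0$ of finite order with $\chi_{0,v_1}=\epsilon$.
We take it so ramified at the finite places $v\in S$ that $\chi_{0,v}^4\neq1$ and $L(s,\tau_{i,v}\otimes\chi_{0,v})=1$ for all $i$.
If $J$ is empty, put $\chi=\chi_0$.
Otherwise $J=\{i\}$ and $n_i=2$.
The central character of $\tau_i\otimes\chi_0$ has non-trivial square, so this representation is not self-dual.
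In this case put $\chi=\chi_0\chi_1$, with $\chi_1$ given by~\ref{L3}.
In both cases $\chi$ satisfies the hypotheses of Lemma~\ref{lem:zero}.
Moreover, $L^S(z,\tau_i\otimes\chi)$ is the whole finite part of $L(z,\tau_i\otimes\chi)$ for every $i$.

At $s=s_1$, the factors of~\eqref{eq:factor} are of the form $L^S(z,\tau_i\otimes\chi)$ with
\[
z\in\frac{e-d_i}{2}+\Z_{\geq0}.
\]
If $z\geq1$, the factor does not vanish by~\ref{L2}.
If $z=\frac12$, then $i\in J$, and it does not vanish by the choice of $\chi$.
If $z\leq0$, then $d_i\geq e$, so $n_i$ is even by our assumption.
Since $z>-(d_i-1)/2$, the archimedean factors are finite at $z$ by Lemma~\ref{lem:blocks}.
The completed function does not vanish at $z$ by~\ref{L2}, and so neither does its finite part.
Hence $L^S(s,\pi\times\chi)$ has no zero at $s_1$, contrary to Lemma~\ref{lem:zero}.
\end{proof}

\begin{corollary}\label{cor:lift}
There are an automorphic character $\nu$ of $H(\A)$ and an integer $r\leq j$ such that $\pi\otimes\nu$ has a non-zero theta lift to $G_r$.
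\end{corollary}
\begin{proof}
Let $(\eta,d)$ be as in Proposition~\ref{prop:block}.
Every other block has $d_i\leq d$.
Indeed, if $d_i>d$, then $n_i$ is even by Lemma~\ref{lem:blocks}, and $2m\geq 2d_i+d>3e$ contradicts~\eqref{eq:range}.

Consider~\eqref{eq:factor} with $\chi=\eta$ at $s=(d+1)/2$.
All factors are evaluated at points $z\geq1$, so none of them vanishes.
One of them is the partial Dedekind zeta function at $z=1$.
By~\eqref{eq:spinor}, the function $L(s,\pi\otimes\nu_\eta)$ has a pole at $(d+1)/2=m-r$, where $0\leq r\leq j\leq m-2$.
We conclude with Theorem~\ref{thm:yamana}.
\end{proof}

\subsection{Injectivity}
Corollary~\ref{cor:lift} does not specify the Schwartz function at infinity.
The following lemma shows that one can use the Kudla--Millson form.
It is a variant of the archimedean argument of~\cite{BMM17}, and we prove it in Appendix~\ref{app:fock}.

\begin{lemma}\label{lem:fock}
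Let $\pi\subset\Ac_j$ be irreducible, with a non-zero theta lift to $G_r$ for some $r\leq j$.
Then $r=j$, and there are $\alpha\in\Hom_{K^0}(\wedge^{qj}\pf,\pi)$, $\varphi\in\Sc_{j,f}$ and $g\in G_j(\A)$ such that
\[
\langle\Theta_j(g,\cdot,\varphi),\alpha\rangle\neq0,
\]
where $\langle\cdot,\cdot\rangle$ is the $L^2$ inner product on $H(F)\backslash H(\A)$.
\end{lemma}

\begin{theorem}\label{thm:inj}
Let $\alpha$ be a harmonic form with class in $P^j(X_\Gamma)$.
Suppose that, for every $\varphi\in\Sc_{j,f}$, it is orthogonal to $\Theta_j(\varphi)$ on a congruence cover where both forms are defined.
Then $\alpha=0$.
\end{theorem}
\begin{proof}
Let $\Hc_0\subset\Hc$ be the space of elements orthogonal to $\nu\cdot\Theta_j(1,\cdot,\varphi)$ for all $\varphi$ and all automorphic characters $\nu$ of $H(\A)$.

We may shrink $\Gamma$ and embed $\alpha$ in $\Hc$ as in Section~\ref{sec:coh}.
Every $\nu$ is trivial on $H_\infty^0$ and on an open subgroup of $K_f$.
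Hence $\langle\nu\Theta_j(1,\cdot,\varphi),\alpha\rangle$ is a finite linear combination of inner products of $\alpha$ with forms $\Theta_j(\omega(k)\varphi)$, where $k\in K_f$, on a congruence cover.
Thus $\alpha\in\Hc_0$, and it suffices to show that $\Hc_0=0$.

Let $\beta\in\Hc_0$.
The continuous function $g\mapsto\langle\Theta_j(g,\cdot,\varphi),\beta\rangle$ is left invariant under $G_j(F)$.
It vanishes on $G_j(\A_f)$, since that group only changes $\varphi$.
By real approximation, $G_j(F)G_j(\A_f)$ is dense in $G_j(\A)$.
Therefore
\begin{equation}\label{eq:vanish}
\langle\Theta_j(g,\cdot,\varphi),\beta\rangle=0\qquad\text{for all $g\in G_j(\A)$, $\varphi\in\Sc_{j,f}$ and $\beta\in\Hc_0$.}
\end{equation}

The space $\Hc_0$ is stable under $K\times H(\A_f)$ and under multiplication by automorphic characters.
It follows that $\pi_j\otimes\Hc_0\subset\Ac_j$ is a subrepresentation that is stable under twisting.
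If it were non-zero, then by Corollary~\ref{cor:lift} it would contain an irreducible $\pi$ with a non-zero theta lift to some $G_r$ with $r\leq j$.
We would have $\Hom_{K^0}(\wedge^{qj}\pf,\pi)\subset\Hc_0$, and Lemma~\ref{lem:fock} would contradict~\eqref{eq:vanish}.
\end{proof}

For a congruence subgroup $\Gamma'$ that fixes $\Theta_j(\varphi)$, let $[\Theta_j(\varphi)]_0$ be the orthogonal projection of its class to $P^j(X_{\Gamma'})$.
If $q=1$, this is the class itself.

\begin{corollary}\label{cor:span}
Every class in $P^j(X_\Gamma)$ becomes, on some congruence cover, a linear combination of classes $[\Theta_j(\varphi)]_0$.
\end{corollary}
\begin{proof}
Let $E$ be the span of these classes in $\varinjlim_{\Gamma'}P^j(X_{\Gamma'})$.
It is stable under $\Gamma$, and each of its elements has a finite orbit.
The orthogonal projection to $P^j(X_\Gamma)$ is the average over this orbit, so it maps $E$ into $E$.
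By Theorem~\ref{thm:inj}, the image has zero orthogonal complement in the finite-dimensional space $P^j(X_\Gamma)$.
Hence $P^j(X_\Gamma)\subset E$.
\end{proof}

\section{Geometric applications}\label{sec:app}

\subsection{Totally geodesic cycles}
In this subsection $q=1$.
The next lemma is the Thom form argument of Kudla and Millson~\cite{KM90}.
We include the proof because their arithmetic groups are different from ours.

\begin{lemma}\label{lem:cycles}
Let $j=2k$ and $\varphi\in\Sc_{j,f}$.
For every sufficiently small congruence subgroup $\Gamma'$, the class of $\Theta_j(\varphi)$ on $X_{\Gamma'}$ is a linear combination of classes of totally geodesic submanifolds of codimension $j$.
\end{lemma}
\begin{proof}
Since $W_{2k}$ is split, we may use the Schr\"odinger model on $\Sc(V^k(\A))$.
There $\theta$ is the sum over $V^k$, and $H_\infty^0$ acts linearly.
Take $\Gamma'$ so small that the function $\varphi$ on $V^k(\A_f)$ is invariant under it.

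At a real place $v$, Morita equivalence identifies $V_v^k$ with $(V_v^\natural)^j$.
The Gram matrix $T(x)\in M_k(D)$ of $x\in V^k$ determines the Gram matrix of the corresponding $j$-tuple at every real place.
We realize $\dom$ as one sheet of the hyperboloid $(z,z)=-1$ in $V_{v_1}^\natural$.
For a tuple $x=(x_1,\dots,x_j)$ at $v_1$, consider
\[
y_x\colon\dom\to\R^j,\qquad z\mapsto\big((x_1,z),\dots,(x_j,z)\big).
\]
Up to a constant, the Kudla--Millson form at $v_1$ is $\exp(-\pi\sum_i(x_i,x_i))\,y_x^*u$, where
\[
u=2^{j/2}\exp(-2\pi|y|^2)\,dy_1\wedge\dots\wedge dy_j.
\]

The base point used in Section~\ref{sec:theta} differs from that of this model by an element of $G_j(F_\infty)$.
We apply the Iwasawa decomposition to this element.
The compact part acts on the Schwartz form by a scalar.
The unipotent part multiplies it by a function of $T(x)$.
The Levi part replaces $x$ by $xa$, with $a\in\GL_j(F_\infty)$.
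Hence
\[
\Theta_j(\varphi)=\sum_Tc_T\,\Omega_T(1),\qquad \Omega_T(t)\coloneqq\sum_{x\in V^k,\ T(x)=T}\varphi(x)\,(t\,y_{xa})^*u,
\]
for some constants $c_T$, and the sum over $T$ converges uniformly.
As $H^j(X_{\Gamma'},\C)$ is finite-dimensional, it suffices to treat one form $\Omega_T(1)$.

Let $C\subset\dom$ be compact.
Among the $x$ with $T(x)=T$ and $\varphi(x)\neq0$, the number of those with $\min_C|y_{xa}|\leq R$ is finite and grows at most polynomially in $R$.
This is because $T$ and $|y_x(z)|$ bound the positive definite majorant of $x$ at $z$.
Thus the series $\Omega_T(t)$ converges with all its derivatives for $t>0$.
If $\xi$ is the Euler vector field on $\R^j$, then
\[
t\frac{d}{dt}\Omega_T(t)=d\sum_{T(x)=T}\varphi(x)\,(t\,y_{xa})^*(\iota_\xi u).
\]
The class of $\Omega_T(t)$ is therefore independent of $t$.

We let $t\to\infty$.
On $C$, the sum of the terms for which $y_x$ has no zero in $C$ tends to $0$, and finitely many terms remain.
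If the $x_i$ are linearly dependent, the term is identically zero.
Otherwise the $x_i$ span a subspace of dimension $j$ of the positive definite space $z^\perp$, for each zero $z$ of $y_x$.
Then $y_{xa}$ is a submersion along its zero set $\dom_x$, and $(t\,y_{xa})^*u$ tends to the current of integration over $\dom_x$.

The set $\dom_x$ is the symmetric space of the unitary group of $x^\perp\subset V$.
This group is anisotropic, so the stabilizer of $x$ in $\Gamma'$ acts cocompactly on $\dom_x$.
It also preserves the orientation.
The limit of $\Omega_T(t)$ on $X_{\Gamma'}$ is thus a finite linear combination of totally geodesic cycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
All three statements may be checked with complex coefficients.
Part~(i) follows from Corollary~\ref{cor:span} and~\eqref{eq:product}, since pure tensors span $\Sc_{j,f}$.

Let $c\in H^j(X_\Gamma,\C)$.
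For a finite cover $p\colon X_{\Gamma'}\to X_\Gamma$ we have $p_*p^*c=\deg(p)c$.
If $j$ is even, then Corollary~\ref{cor:span} and Lemma~\ref{lem:cycles} write $p^*c$ as a combination of totally geodesic cycles, for a suitable $p$.
Applying $p_*$ gives~(ii).

If $j$ is odd, then by~(i) some $p^*c$ is a sum of products $a\cup b$, with $a$ of degree $1$ and $b$ of degree $j-1$.
By~(ii) for $\Gamma'$, we may take $b$ to be the class of a totally geodesic immersion $i\colon Y\to X_{\Gamma'}$.
For $j=1$ we take $Y=X_{\Gamma'}$.
Then $p_*(a\cup b)=(p\circ i)_*i^*a$, which gives~(iii).
\end{proof}

The passage from cup products to central extensions is the one used by Stover and Toledo for ball quotients~\cite{ST22}.

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Let $E_c$ be the extension with class $c\in H^2(\Gamma,\Z)$.
Linearity can be checked on a subgroup of finite index.
By Theorem~\ref{thm:hyp}(i), we may therefore assume that $Nc$ is the pull-back of a class under a homomorphism $\Gamma\to\Z^b$, for some $N\geq1$.
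That class defines a central extension $M$ of $\Z^b$ by $\Z$.
The group $M$ is finitely generated and nilpotent, hence linear.
Multiplication by $N$ on the central subgroup embeds $E_c$ in $E_{Nc}$, and $E_{Nc}=\Gamma\times_{\Z^b}M$ is a subgroup of $\Gamma\times M$.
Thus $E_c$ is linear.
It is finitely generated, so it is residually finite by Malcev's theorem.
\end{proof}

\subsection{Algebraic cycles}
\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
Let $q=2$.
By~\ref{C4} we have $H^{2,0}(X_{\Gamma'})=0$ for every $\Gamma'$.
The Lefschetz theorem on $(1,1)$-classes shows that $H^2(X_{\Gamma'},\C)$ is spanned by divisor classes.
Let $R$ be the subalgebra of $\varinjlim H^*(X_{\Gamma'},\C)$ generated by these classes.
It contains the K\"ahler class $\lambda$, and by~\eqref{eq:product} it contains the classes of the forms $\Theta_j(\varphi)$.

We show by induction on $j$ that $R$ contains all classes of type $(j,j)$, the case $j=0$ being clear.
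The Lefschetz decomposition reads
\[
H^{j,j}(X_{\Gamma'})=P^j(X_{\Gamma'})\oplus\lambda H^{j-1,j-1}(X_{\Gamma'}).
\]
The second summand lies in $R$ by induction.
Hence the projections $[\Theta_j(\varphi)]_0$ lie in $R$, and Corollary~\ref{cor:span} shows that the first summand does too.
This proves the first assertion.

Pushing forward from the covers, we see that $H^{j,j}(X_\Gamma)$ is spanned over $\C$ by algebraic cycles.
A rational class in the complex span of rational classes lies in their rational span.
This gives the Hodge conjecture in codimension $j$.
The case of codimension $n-j$ follows from the hard Lefschetz theorem.
\end{proof}

\appendix
\section{The Fock model}\label{app:fock}
In this appendix we prove Lemma~\ref{lem:fock}.

\subsection{Joint harmonics}
Let $\mathcal{P}$ be the Fock space of the pair $\Sp_{2r}(\R)\times\Or(n,q)$.
It is the ring of polynomials in $r$ vectors $z_1,\dots,z_r\in\C^n$ and $r$ vectors in $\C^q$.
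We label the irreducible representations of $K_1=\Or(n)\times\Or(q)$ by pairs of partitions $(\lambda,\lambda')$, and write $\ell(\lambda)$ for the number of rows of $\lambda$.
We use the following results of Kashiwara--Vergne~\cite{KV78} and Howe~\cite[Sections~3 and~4]{How89}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The type $(\lambda,\lambda')$ occurs in $\mathcal{P}$ if and only if $\ell(\lambda),\ell(\lambda')\leq r$.
Its \emph{degree}, the least polynomial degree in which it occurs, is $|\lambda|+|\lambda'|$.
\item\label{H2} It occurs in the joint harmonics if and only if $\ell(\lambda)+\ell(\lambda')\leq r$.
\item\label{H3} Let $\sigma$ be an irreducible module for $\Or(n,q)$ that is a quotient of $\mathcal{P}$.
Every $K_1$-type of $\sigma$ of minimal degree occurs in the joint harmonics.
The joint harmonics of that type generate the maximal $\sigma$-isotypic quotient of $\mathcal{P}$ as a module for the dual pair.
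\end{enumerate}

\subsection{Proof of Lemma~\ref{lem:fock}}
By continuity, the pairing~\eqref{eq:lift} is non-zero on some $\Phi$ whose archimedean part lies in the Fock space.
Hence $\pi_v$ is a quotient of the Fock space at every real place $v$.

If $v\neq v_1$, then $\pi_v$ is the trivial character or the determinant of $\Or(2m)$.
The determinant does not occur because $r<2m$.
So $\pi_v$ is trivial, and its isotypic component is generated by the Gaussian.

Let $\sigma=\pi_{v_1}$.
Every $K_1$-type $(\lambda,\lambda')$ of $\sigma$ has $\ell(\lambda)\leq r\leq j<n/2$ by~\ref{H1}.
Thus $\lambda$ is its highest weight for $\SO(n)$.
By~\ref{C2}, it has exactly $j$ rows, each of length at least $q$.
In particular $r=j$.

By~\ref{H2} and~\ref{H3}, every type of minimal degree in $\sigma$ is of the form $(\lambda,\emptyset)$.
Fix one of them.
The module $\sigma$ also has a type $((q^j),\lambda')$ that restricts to $\mu_j$, and $\lambda'$ is either empty or $(1^q)$.
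The central element $-1$ acts on $\sigma$ by a scalar, so the degrees of all its types have the same parity.
Suppose that $\lambda\neq(q^j)$.
Then
\[
qj<|\lambda|\leq qj+|\lambda'|\leq qj+2,\qquad |\lambda|\equiv qj+|\lambda'|\pmod 2.
\]
It follows that $\lambda'\neq\emptyset$ and $|\lambda|=qj+|\lambda'|$.
So $((q^j),\lambda')$ has minimal degree although $\lambda'\neq\emptyset$, which is impossible.
Hence $((q^j),\emptyset)$ is a type of minimal degree in $\sigma$.

Let $w_1,\dots,w_j\in\C^n$ be a basis of an isotropic subspace.
As $r=j$, the joint harmonics of type $((q^j),\emptyset)$ form a single copy $\mathcal{M}$ of $\mu_j$, generated by the polynomial
\[
\Delta\coloneqq\det\big((w_a,z_b)\big)_{1\leq a,b\leq j}^{\,q}.
\]
In the Fock model, the Kudla--Millson form is a non-zero multiple of
\[
\bigwedge_{b=1}^j\ \bigwedge_{l=1}^q\ \sum_{i=1}^nz_{ib}\,\omega_{il},
\]
where the $\omega_{il}$ are the coordinates on $\pf\cong\C^n\otimes\C^q$; see~\cite{KM90}.
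Let $f_1,\dots,f_q$ be the standard basis of $\C^q$.
The vector $\bigwedge_{a,l}w_a\otimes f_l$ generates $\mu_j\subset\wedge^{qj}\pf$, and the displayed form takes the value $\pm\Delta$ on it.
Thus the Kudla--Millson form maps $\mu_j$ isomorphically onto $\mathcal{M}$.

By~\ref{H3}, there are $\varphi\in\Sc_{j,f}$ and $g\in G_j(\A)$ such that the $K^0$-invariant sesquilinear pairing
\[
\mu_j\times\pi\to\C,\qquad (X,f)\mapsto B\big(\phiKM{j}(X)\otimes\varphi,f\big)(g)
\]
is non-zero.
It is then non-zero on $\mu_j\times\alpha(\mu_j)$ for some $\alpha\in\Hom_{K^0}(\mu_j,\pi)$.
By Schur's lemma, it is a non-zero multiple of the inner product of $\mu_j$ there.
Summing over an orthonormal basis of $\mu_j$, we obtain $\langle\Theta_j(g,\cdot,\varphi),\alpha\rangle\neq0$.\qed

\begin{thebibliography}{BLMM17}

\bibitem[Art13]{Art13} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

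\bibitem[BC13]{BC13} N.~Bergeron and L.~Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour la topologie des vari\'et\'es hyperboliques}, Invent. Math. 192 (2013).

\bibitem[BLMM17]{BLMM17} N.~Bergeron, Z.~Li, J.~Millson and C.~Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).

\bibitem[BMM16]{BMM16} N.~Bergeron, J.~Millson and C.~Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem[BMM17]{BMM17} N.~Bergeron, J.~Millson and C.~Moeglin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017), no.~15.

\bibitem[FH95]{FH95} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).

\bibitem[How89]{How89} R.~Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).

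\bibitem[IP23]{IP23} A.~Ichino and K.~Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, Forum Math. Pi 11 (2023).

\bibitem[JS76]{JS76} H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[JS81]{JS81} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[KV78]{KV78} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem[Kud94]{Kud94} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[KM86]{KM86} S.~Kudla and J.~Millson, \emph{The theta correspondence and harmonic forms I}, Math. Ann. 274 (1986).

\bibitem[KM90]{KM90} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

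\bibitem[KR94]{KR94} S.~Kudla and S.~Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

\bibitem[Li92]{Li92} J.-S.~Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[LM93]{LM93} J.-S.~Li and J.~Millson, \emph{On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group}, Duke Math. J. 71 (1993).

\bibitem[LRS95]{LRS95} W.~Luo, Z.~Rudnick and P.~Sarnak, \emph{On Selberg's eigenvalue conjecture}, Geom. Funct. Anal. 5 (1995).

\bibitem[Moe97]{Moe97} C.~Moeglin, \emph{Non nullit\'e de certains rel\`evements par s\'eries th\^eta}, J. Lie Theory 7 (1997).

\bibitem[RV93]{RV93} M.~S.~Raghunathan and T.~N.~Venkataramana, \emph{The first Betti number of arithmetic groups and the congruence subgroup problem}, Contemp. Math. 153 (1993).

\bibitem[Shi24]{Shi24} S.~W.~Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).

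\bibitem[VZ84]{VZ84} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[Yam14]{Yam14} S.~Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).

\end{thebibliography}
\end{document}
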